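# Labelled and unlabelled random planar graphs converge to the Brownian sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a uniform connected planar graph on $n$ vertices, with distances scaled by a constant times $n^{-1/4}$, converges to the Brownian sphere. This holds both for labelled graphs and for graphs taken up to isomorphism. We also prove that the number of unlabelled planar graphs is asymptotic to $g\,n^{-7/2}\gamma^n$, with $27.22<\gamma<27.71$.

## 1. Introduction

Graphs are simple, while maps may have loops and multiple edges. We write $v(G)$, $e(G)$ and $d_G$ for the number of vertices, the number of edges and the graph distance. Finite metric spaces carry their uniform probability measure. Let $\mathbf S$ be the Brownian sphere [LG, Mi13]. Convergence to $\mathbf S$ always means convergence in distribution for the Gromov–Hausdorff–Prokhorov (GHP) topology.

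**Theorem 1.** *Let $G_n$ be uniform among the connected planar graphs on $\{1,\dots,n\}$, or uniform among their isomorphism classes. In each case there is a constant $c>0$ such that*
$$\big(V(G_n),\;c\,n^{-1/4}d_{G_n}\big)\longrightarrow \mathbf S .$$
*The same holds for the largest component of a uniform labelled or unlabelled planar graph.*

**Theorem 2.** *The numbers of unlabelled planar graphs and of unlabelled connected planar graphs on $n$ vertices are asymptotic to*
$$g\,n^{-7/2}\gamma^n\qquad\text{and}\qquad g'\,n^{-7/2}\gamma^n ,$$
*where $g,g'>0$ and $27.22<\gamma<27.71$.*

We do not obtain closed forms for these constants.

**Previous results.** Giménez and Noy [GN] counted labelled planar graphs, and Stufler [S1] found their local limit. The best result on their global metric was that the diameter is $n^{1/4+o(1)}$, due to Chapuy, Fusy, Giménez and Noy [CFGN]. Convergence to $\mathbf S$ was known for labelled *cubic* planar graphs [AFL, S3], whose 3-connected components are dual to triangulations. It was also known for many families of maps, recently including irreducible quadrangulations [F] and non-separable maps [S5].

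The problem of counting planar graphs goes back to Harary (see [Tu]). In the unlabelled case, the growth constant was known to lie between $27.22$ [GN] and $30.061$ [BGHPS], with no asymptotic formula. Stufler [S4] recently obtained such a formula for unlabelled cubic planar graphs.

**Method.** A random planar graph consists of a giant 3-connected core whose edges are replaced by small networks. Its metric is therefore a first-passage metric on the core. A suitably vertex-weighted random map has the same kind of core, with different edge lengths. The proof has two new ingredients.

* Section 3 shows that every finite-range first-passage metric on vertex-weighted maps is asymptotically a multiple of the graph distance. Results of this kind were known for triangulations [CLG] and for uniform quadrangulations and uniform maps [Le]. We use a decomposition in the spirit of Krikun [K] and the subadditivity idea of Curien and Le Gall, but we need no explicit offspring law.
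* Sections 5 and 6 obtain the giant core from coefficientwise *inequalities* between generating series. These hold equally for labelled and unlabelled graphs, so no cycle index is needed.

We pass from the core of the map to the core of the graph by Stufler's common-core transfer [S5].

Below, $c$ and $C$ are positive constants that may change from line to line. "W.h.p." means with probability tending to $1$.

## 2. Results used

### 2.1 Three-connected maps

Let $t(v,m)$ count rooted 3-connected planar maps with $v\ge4$ vertices and $m$ edges, and put
$$Q(X,Y)=\sum t(v,m)X^{v-2}Y^{m-1}.$$
Given $X>0$, let $\mathsf T_m$ be such a map with $m$ edges, chosen with probability proportional to $X^v$.

**(P1)** [MS, BGW] With $r=XY(1+s)^2$ and $s=Y(1+r)^2$,
$$Q=Y\Big(\frac1{1+XY}+\frac1{1+Y}-1-\frac{(1+r)^2(1+s)^2}{(1+r+s)^3}\Big).$$
The radius of convergence $Y=Y_c(X)$ of $Q(X,\cdot)$ is given by the *critical curve*
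$$X=\frac{(1+r)(3r-1)^3}{16r},\qquad Y=\frac1{(1+r)(3r-1)},\qquad s=\frac{1+r}{3r-1}\qquad(r>\tfrac13).$$

**(P2)** [BW88] With $i=v-1$ and $j=m-i$, we have $t(v,m)\sim\frac1{3^5ij}\binom{2i}{j+3}\binom{2j}{i+3}$ uniformly as $m\to\infty$. By Stirling's formula, on the critical curve
$$\sum_v t(v,m)X^vY^m\sim c_X\,m^{-5/2}.$$
Moreover, there is $\beta=\beta(X)$ such that $|v(\mathsf T_m)-\beta m|\le m^{0.6}$ except with superpolynomially small probability. Maps satisfying this bound are called *typical*.

**(P3)** [BW85] Uniformly in $v$, only $o(t(v,m)/m)$ unlabelled 3-connected planar graphs with $v$ vertices and $m$ edges have a nontrivial automorphism.

**(P4)** [CFGN] For fixed $X$, $\operatorname{diam}\mathsf T_m\le m^{0.3}$ except with superpolynomially small probability.

### 2.2 Vertex-weighted maps

Give a rooted planar map the weight $w(M)=x^{v(M)}z^{e(M)}$. The radius of convergence $z_c(x)$ of $\sum w(M)$ is given by [BCR]
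$$x=\frac{t^3(2+t)}{1+2t},\qquad z_c=\frac{1+2t}{4(1+t+t^2)^2}\qquad(t>0).$$
Fix $x>0$ and take $z=z_c(x)$. Let $M_n$ be chosen proportionally to $w$ among maps with $n$ vertices. By Euler's formula, $M_n$ is a Boltzmann map with weight $x^{-1}(xz)^{k/2}$ for each face of degree $k$. This weight sequence is regular critical in the sense of [Mi06]; see [S2]. Hence:

**(M1)** [Mi06, Mi08] $\sum_{v(M)=n}w(M)\sim c\,n^{-5/2}$.

**(M2)** [ABA] $(V(M_n),c\,n^{-1/4}d_{M_n})\to\mathbf S$ for some $c>0$.

Our face degrees are unbounded, so we recall why this is harmless in (M2). For any regular critical weights, the encoding mobile is a critical multitype Galton–Watson tree with exponential moments, whose label increments are centred after symmetrization [Mi06]. The symmetrized mobile converges to the Brownian snake, with equidistributed types [Mi08]. The symmetrization theorem of [ABA], which makes no assumption on degrees, transfers this to the mobile itself. Le Gall's re-rooting argument [LG, §8] then gives (M2).

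Put $\kappa=-z_c(x)/(xz_c'(x))>0$. For $\epsilon>0$ and small $\theta>0$, both points $(xe^{\mp\kappa\theta-\epsilon\theta},ze^{\pm\theta})$ lie strictly below the curve $z_c$. This gives:

**(M3)** For every $\epsilon>0$ there is $\theta>0$ with $\sum_M w(M)\,e^{\theta(|e(M)-\kappa v(M)|-\epsilon v(M))}<\infty$.

In particular $\sum w(M)e(M)<\infty$, and $e(M_n)/n\to\kappa$ with exponentially small deviation probabilities.

We also use the following consequence of (M2).

**(M4)** For every $\epsilon>0$ there is $\delta>0$ such that, for large $n$, the following hold in $M_n$ with probability at least $1-\epsilon$.

* Every ball of radius $\epsilon n^{1/4}$ has at least $\delta n+1$ vertices.
* No vertex set of diameter at most $\delta n^{1/4}$ separates two vertices that are both at distance at least $\epsilon n^{1/4}$ from it.

The first assertion holds because the measure of $\mathbf S$ has full support. If the second failed, then with positive probability $\mathbf S$ would be a union of two closed sets, neither a singleton, meeting in one point. This is impossible because $\mathbf S$ is homeomorphic to the 2-sphere [LGP].

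## 3. First-passage percolation on vertex-weighted maps

Give the edges of a map independent uniform marks in $[0,1]$. A *local rule* assigns to each edge $e$ a length $\omega(e)\in[a,b]$. This length is a measurable function of the marked multigraph induced on the vertices within distance $r_0$ of $e$, with $e$ distinguished. Here $0<a\le b$ and $r_0$ are fixed. Let $d_\omega$ be the resulting shortest-path metric.

**Theorem 3.** *For every $x>0$ and every local rule there is $c_\omega\in[a,b]$ such that*
$$\max_{u,u'\in V(M_n)}|d_\omega(u,u')-c_\omega d_{M_n}(u,u')|=o_p(n^{1/4}).$$

### 3.1 A pointed map is a tree of cells

**Layers.** Let $M$ be a rooted map with a distinguished vertex $o$. Call $h=d_M(o,\cdot)$ the height, and let $D$ be the height of the root vertex. In the root corner, attach an extra edge leading to a new vertex $*$ of height $D+1$.

For $0\le j\le D+1$, let $O_j$ be the component of $*$ in the subgraph induced by $\{h>D-j\}$. The sets $L_j=O_{j+1}\setminus O_j$, for $0\le j\le D$, partition $V(M)$.

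For $j\le D$ the complement of $O_j$ is connected, because a geodesic to $o$ that starts outside $O_j$ never enters it. So the edges leaving $O_j$ form a minimal cut. They join vertices of height $D-j+1$ in $L_{j-1}$ to vertices of height $D-j$ in $L_j$, where $L_{-1}=\{*\}$.

Cut the sphere along nested simple closed curves dual to these cuts. For $j<D$, this leaves $L_j$ drawn on a cylinder, with half-edges going to the top (*up-legs*) and to the bottom (*down-legs*). It is a *layer*, meaning that it has legs of both kinds and:

1. every vertex with an up-leg has a down-leg;
2. every connected component has an up-leg.

The last part $L_D$ is a *cap*: a connected map in a disc, all of whose up-legs are attached to $o$.

Conversely, stack $D$ layers with matching legs, the first having a single up-leg, and close the stack with a cap. All vertices of layer $j$ then have height at least $D-j$. By condition 1, those with a down-leg have height exactly $D-j$. By condition 2, the layers above layer $j$ together with $*$ form a connected set, which is therefore $O_j$. So the decomposition is bijective.

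**Cells.** By planarity, up-legs and down-legs do not interlace around a vertex of a layer. For a vertex with an up-leg, its *exit* is the first down-leg met when turning counterclockwise from its up-legs. Cut the layer along all up-legs and exits. Between two consecutive up-legs lies a *cell*, of one of two kinds.

* A *triangle*. The two up-legs end at the same vertex and enclose an arbitrary rooted map attached there. Put $\xi=0$.
* A *rectangle*. Its left and right sides each consist of an up-leg, a vertex and its exit. It contains $\xi-1\ge0$ further down-legs, none of them at the right vertex. Every inner vertex is connected within the cell to a side vertex.

The two sides of a rectangle are identified in the cylinder when it is the only rectangle of its layer.

There are no constraints between different cells. A cyclic sequence of cells glues to a layer if it contains a rectangle, and to a cap otherwise. Cutting recovers the sequence.

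The bottom of a cell consists of $\xi$ arcs, each of which is the top of a cell in the next layer. Call these cells its children. Pointed rooted maps thus correspond bijectively to finite plane trees of cells. Generation $j$ forms $L_j$, and the tree has height $D$.

**Weights.** A cell *owns* the edge containing its left up-leg, its inner edges and inner vertices, and, if it is a rectangle, its left vertex. Each edge, and each vertex other than $o$ and $*$, has exactly one owner. Let $w(\mathsf c)$ be the weight of what the cell $\mathsf c$ owns.

The total weight of all trees is $\Omega=(z/x)\sum v(M)w(M)$, which is finite by (M1). It satisfies $\Omega=\sum_{\mathsf c}w(\mathsf c)\Omega^{\xi(\mathsf c)}$. Hence, under the law $\mathbb P$ proportional to $w$ on pointed rooted maps, the tree is a Galton–Watson tree with independent cells of law $w(\mathsf c)\Omega^{\xi(\mathsf c)-1}$. We let each cell carry the marks of the edges it owns.

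Let $Z_j$ be the size of generation $j$. Let $\sigma_j$ be the number of vertices owned by generations $j,j+1,\dots$, and put $\sigma=\sigma_0=v(M)-1$. Since the tree is almost surely finite, and by (M1),
$$\mathbb E Z_j\le1,\qquad \mathbb P(\sigma=n)\sim c\,n^{-3/2}.\tag{1}$$
Conditioning on $\sigma=n-1$ gives $M_n$ with a uniform vertex $o$.

### 3.2 Two estimates

**Lemma 4.** *(a) The probabilities $\pi_k=\mathbb P(D\ge k)$ satisfy $0<\pi_k\le Ck^{-2}$.*

*(b) If an event $\mathcal E$ depends only on the cells of generations less than $j$, then*
$$\mathbb P(\mathcal E,\ \sigma_j\ge\delta n\mid\sigma=n-1)\le C\delta^{-1}n^{1/2}\,\mathbb P(\mathcal E).$$

*Proof.* (a) Positivity is clear. For $\lambda>0$ put
$$\zeta_\lambda=\mathbb E\big[Z_1e^{-\lambda(\sigma-\sigma_1)}(\mathbb Ee^{-\lambda\sigma})^{Z_1-1}\big].$$
Let $f\ge0$ be a function of trees, and let $\mathsf t_u$ be the subtree at $u$. The branching property gives
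$$\mathbb E\Big[e^{-\lambda\sigma}\sum_{u\text{ in generation }j}f(\mathsf t_u)\Big]=\zeta_\lambda^{\,j}\,\mathbb E[e^{-\lambda\sigma}f].\tag{2}$$
Taking $f=\sigma$ yields $\zeta_\lambda^{\,j}\,\mathbb E[\sigma e^{-\lambda\sigma}]\le\mathbb E[\sigma e^{-\lambda\sigma};D\ge j]$.

For small $\lambda$, (1) shows that the values $\sigma\in[1/\lambda,2/\lambda]$ contribute at least a fixed fraction of $\mathbb E[\sigma e^{-\lambda\sigma}]$. Given such a value, $\lambda^{1/4}D$ is tight by (M2). Hence $\zeta_\lambda^{\,j}\le1-c$ for $j=\lceil C\lambda^{-1/4}\rceil$.

So if $\lambda=Lk^{-4}$ with $L$ a large constant, then $\zeta_\lambda^k\le1/8$ for large $k$. Now (2) with $f=\mathbf 1_{D\ge k}$ gives
$$\pi_{2k}\le\mathbb E[1-e^{-\lambda\sigma}]+\zeta_\lambda^k\pi_k\le Ck^{-2}+\pi_k/8 .$$
Thus $4^i\pi_{2^i}$ is bounded, which proves (a).

(b) Let $S_p$ be a sum of $p\ge1$ independent copies of $\sigma$. By (1) and Gnedenko's local limit theorem, all atoms of $S_{p-1}$ are at most $Cp^{-2}$. Therefore
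$$s\,\mathbb P(S_p=s)=p\sum_i i\,\mathbb P(\sigma=i)\,\mathbb P(S_{p-1}=s-i)\le Cp\Big(p^{-2}\sum_{i\le p^2}i^{-1/2}+p^{-1}\Big)\le C.$$
Given the generations less than $j$, the variable $\sigma_j$ is distributed as $S_{Z_j}$. So it takes any prescribed value $s\ge\delta n$ with probability at most $C/(\delta n)$. Divide by $\mathbb P(\sigma=n-1)$. ∎

### 3.3 Crossing a strip

A *strip* is the graph formed by $k$ consecutive layers. Its *top vertices* carry the up-legs of its first layer, and its *bottom vertices* carry the down-legs of its last layer.

We also use *plane strips*, obtained by gluing the first $k$ generations of a two-sided infinite sequence of independent trees. Since $\pi_k>0$, every generation is infinite in both directions and these strips are locally finite.

Starting from an up-leg and repeatedly taking exits gives its *exit path*. This path separates the descendants of the cells on its two sides.

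Within a strip, give length $b$ to every edge with an endpoint within distance $r_0$ of a top or bottom vertex. Give all other edges their length $\omega$. These modified lengths depend only on the strip. They dominate $\omega$, and they can only decrease when layers are added.

For a top vertex $u$, let $\tau(u)$ be $b$ plus the least modified length of a path in the strip from $u$ to a bottom vertex. Every such path has at least $k-1$ edges, and the exit path has exactly $k-1$. So $ak\le\tau(u)\le bk$. Consequently $\tau(u)$ is determined by the ball of radius $bk/a+r_0+1$ around $u$ in the strip, together with its marks and its top and bottom vertices.

Let $\tau_k$ be the value of $\tau$ at the vertex of up-leg number $0$ in the plane strip with $k$ layers.

**Lemma 5.** *There is $c_\omega\in[a,b]$ such that $\tau_k/k\to c_\omega$ in probability.*

*Proof.* Given the first $k$ generations, choose an optimal path and a down-leg at its end. The subtrees at generation $k$, indexed from this leg, are again independent trees, and they are independent of the first $k$ generations. Hence $\tau_{k+l}\le\tau_k+\tau'_l$, where $\tau_l'$ is a copy of $\tau_l$ independent of those generations.

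Put $c_\omega=\inf_l\mathbb E\tau_l/l$. Iterating the inequality and applying the law of large numbers gives $\mathbb P(\tau_k>(c_\omega+\epsilon)k)\to0$ for each $\epsilon>0$. Since $\tau_k/k$ is bounded and has mean at least $c_\omega$, the lemma follows. ∎

We return to the finite map under $\mathbb P$. Put $B=2b/a+10$ and fix $\epsilon>0$. Let $\mathcal E_{j,k}$ be the event that $Z_{j+k}\ge1$ and that, in the strip $L_j\cup\dots\cup L_{j+k-1}$,

* two top vertices are at graph distance more than $Bk$, and
* some top vertex $u$ has $|\tau(u)-c_\omega k|>\epsilon k$.

This event depends only on the cells of generations less than $j+k$.

**Lemma 6.** $\sup_{j\ge k}\mathbb P(\mathcal E_{j,k})=o(k^{-2})$.

*Proof.* By (1) and Lemma 4(a), for every $L$,
$$\mathbb P(\mathcal E_{j,k})\le\frac1{Lk^2}+\frac C{k^2}\max_{1\le p\le Lk^2}\mathbb P(\mathcal E_{j,k}\mid Z_j=p).$$
It suffices to show that the maximum tends to $0$ for fixed $L$.

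Given $Z_j=p$, the strip is built from $p$ independent trees arranged cyclically. Split them into at most $q$ consecutive groups, each of at most $\lceil Lk^2/q\rceil$ trees. Call the up-legs between groups *grid legs*, and their vertices *grid vertices*.

Put $\delta=\min(\frac12,\frac\epsilon{4b})$. By Lemma 4(a), for large $k$ the probability that some group contains two trees of height at least $\delta k$ is at most $C_{L,\delta}/q$. Suppose no group does. Then each up-leg at the top is separated from some grid leg only by trees of height less than $\delta k$. The two exit paths meet within $\delta k$ steps. So every top vertex is within distance $2\delta k$ of a grid vertex.

On $\mathcal E_{j,k}$, it follows that some grid vertex $u$ has $|\tau(u)-c_\omega k|>\epsilon k/2$. It also follows that some grid vertex $u'$ is at distance more than $(b/a+3)k$ from $u$. For large $k$, the exit path through $u'$ then avoids the ball that determines $\tau(u)$.

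Cut the cylinder along this exit path, and extend the resulting row of $p$ trees by independent trees on both sides. This does not change $\tau(u)$. For each fixed pair of grid legs, the construction produces a plane strip with its original law. Hence
$$\mathbb P(\mathcal E_{j,k}\mid Z_j=p)\le C_{L,\delta}/q+q^2\,\mathbb P(|\tau_k-c_\omega k|>\epsilon k/2).$$
Let $k\to\infty$ and then $q\to\infty$. ∎

### 3.4 Proof of Theorem 3

Fix $\epsilon>0$, take $\delta$ from (M4), and put $k=\lfloor\min(\epsilon,\delta/B)\,n^{1/4}\rfloor$. In $M_n$, pointed at a uniform vertex $o$, consider the strips of $k$ layers starting at the multiples $j$ of $k$ with
$$\epsilon n^{1/4}\le j\le D-k-\epsilon n^{1/4}.$$
They cover all but $4\epsilon n^{1/4}$ of the layers.

The top vertices of such a strip separate the root vertex from $o$, and are at distance at least $\epsilon n^{1/4}$ from both. On the event of (M4), their diameter therefore exceeds $Bk$. On that event we also have $\sigma_{j+k}\ge\delta n$, because the ball of radius $\epsilon n^{1/4}$ around $o$ lies below the strip.

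Since $D/k$ is tight, Lemmas 4(b) and 6 apply with a union bound. With probability at least $1-\epsilon-o(1)$, every top vertex of every one of these strips satisfies $|\tau(u)-c_\omega k|\le\epsilon k$.

To bound $d_\omega(\mathrm{root},o)$ from above, concatenate optimal crossings of the strips and use exit paths in the remaining layers.

For the lower bound, any path from the root to $o$ contains a top-to-bottom crossing of each strip. Take the last vertex of such a crossing within distance $r_0$ of the top, and the first later vertex within distance $r_0$ of the bottom. Between them, the true and modified lengths agree except on the first and last edges. So the crossing has $\omega$-length at least $\min_u\tau(u)-(2r_0+3)b$.

Together these bounds give
$$|d_\omega(\mathrm{root},o)-c_\omega D|\le\epsilon D+5b\epsilon n^{1/4}$$
with probability at least $1-\epsilon-o(1)$. Since $\epsilon$ is arbitrary, the left side is $o_p(n^{1/4})$.

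By re-rooting invariance, the estimate of the theorem thus holds for all but an $o_p(1)$ fraction of pairs (corner, vertex). By (M3) and (M4), every ball of radius $\epsilon n^{1/4}$ contains a fraction of the corners and of the vertices that is bounded below in probability. Since $d_\omega\le b\,d_{M_n}$, the estimate extends to all pairs. ∎

## 4. Independent lengths on a fixed graph

Let $\nu$ be a law on $[1,\infty)$ with an exponential tail. Give the edges of a connected graph $T$ independent lengths of law $\nu$. Let $d_\nu$ be the resulting metric, and put $\bar d_\nu=\mathbb E\,d_\nu$. Then $\bar d_\nu$ is a metric determined by $T$, and $d_T\le\bar d_\nu\le Cd_T$.

**Lemma 7.** *If $T$ has $m$ edges and diameter at most $m^{0.3}$, then $\max|d_\nu-\bar d_\nu|\le m^{0.2}$ with probability $1-O(m^{-2})$, uniformly in $T$.*

*Proof.* Truncating the lengths at $b=\log^2m$ changes probabilities and expectations by superpolynomially small amounts. After truncation, a geodesic has at most $bm^{0.3}$ edges. Changing the lengths increases a distance by at most $b$ times the number of changed edges on its geodesic. Talagrand's convex distance inequality [Ta] therefore bounds the probability of a deviation $t$ from the median by $4\exp(-t^2/(4b^3m^{0.3}))$. This also puts the mean within $o(m^{0.2})$ of the median. Take a union bound over pairs of vertices. ∎

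The next lemma uses the concave ordering of van den Berg and Kesten [BK].

**Lemma 8.** *Let $0<\epsilon\le1$. Suppose $W\sim\nu$ and $W'\sim\nu'$, both at least $1$, are coupled with $\mathbb E|W-W'|\le\epsilon\,\nu(\{1\})/2$. Then on every graph*
$$(1+\epsilon)^{-1}\bar d_\nu\le\bar d_{\nu'}\le(1+\epsilon)\bar d_\nu .$$

*Proof.* For $t\ge1+\epsilon$ we have $\mathbb E\min((1+\epsilon)W,t)\ge\mathbb E\min(W,t)+\epsilon\,\nu(\{1\})$. It follows that
$$\mathbb E\min(W',t)\le\mathbb E\min((1+\epsilon)W,t),\qquad \mathbb E\min(W,t)\le\mathbb E\min((1+\epsilon)W',t).$$
For $t<1+\epsilon$ these two inequalities are trivial. As a function of a single edge length $y$, a distance has the form $\text{const}+\min(y,t)$ with $t\le\infty$. Replace the edge lengths one at a time. ∎

## 5. Networks

We treat three models together:

* **(L)** labelled graphs, with exponential generating series;
* **(U)** unlabelled graphs, with ordinary generating series;
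* **(M)** maps, with ordinary generating series and a fixed weight $z=z_c(x_0)$ per edge.

### 5.1 Decompositions

We use Tutte's decomposition into 2-connected and 3-connected components; see [GNR, S1].

A *network* has two ordered poles and becomes 2-connected and planar when a new edge is added between them. It is simple in (L) and (U), and embedded in (M). Every network is a single edge, a series composition, a parallel composition, or *polyhedral*. A polyhedral network is a rooted 3-connected map whose root edge is deleted and whose other edges are replaced by networks. We fix an orientation of the edges of every rooted 3-connected map.

In (L) and (U), let $\mathcal A$ be the class of vertex-rooted connected planar graphs, counted by vertices. Let $\mathcal N$ be the class of networks with an $\mathcal A$-object attached at each non-pole vertex. Isomorphisms fix the root and each pole.

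In (M), let $\mathcal A$ consist of a single vertex. Let $\mathcal N$ be the class of networks with a rooted map inserted after each half-edge.

The size of an $\mathcal N$-object is its number of non-pole vertices, and $\ell$ denotes the distance between its poles. The generating series are $A(x)$ and $N(x)$.

The *cores* of a graph or map are its 3-connected components. For a network, we first add the edge between the poles. A connected graph or map with a distinguished core $T$ is obtained by *decorating* $T$: each vertex receives an $\mathcal A$-object and each edge is replaced by an $\mathcal N$-object. Its other cores are cores of the decorations.

Write $\preceq$ for coefficientwise inequality. In (L) and (U),
$$A\preceq x+A^2N,\qquad N\preceq1+(1+N)\big(AN^2+Q(A,N)\big).\tag{3}$$
For the first relation, choose an edge at the root, if there is one. Its block gives an $\mathcal N$-object, and an $\mathcal A$-object hangs at each end of the edge. For the second, a network other than the single edge has a parallel component that is series or polyhedral, and the rest is empty or a network. Choose such a component. Then choose a cut vertex in the series case, or an embedding of the core in the polyhedral case.

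In (M), let $R$ count rooted maps by non-root vertices, and let $S$ and $P$ count series and parallel $\mathcal N$-objects. With $Q=Q(A,N)$, the standard exact equations are
$$\begin{gathered}A=x,\qquad R=1+zR^2(1+x+xN),\qquad N=zR^2+S+P+Q,\\ S=xN(zR^2+P+Q),\qquad P=N(zR^2+S+Q).\end{gathered}\tag{4}$$

Write (3) or (4) as $\mathbf U\preceq\mathbf F(x,\mathbf U)$. Once all choices are fixed, this relation comes from an injection that splits each object into *children*, displaying at most one rooted core. The remaining cores of the object are those of its children. Iterating gives the *parse tree* of the object.

By Whitney's theorem, a polyhedral network arises from at most two decorated rooted maps. So in all three models
$$N\succeq\tfrac12Q(A,N).\tag{5}$$

Let $\rho>0$ be the radius of convergence of $\mathbf U$, and put $X=A(\rho)$ and $Y=N(\rho)$. Let $J$ be the Jacobian matrix $\partial\mathbf F/\partial\mathbf U$ at $(\rho,\mathbf U(\rho))$.

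### 5.2 The decomposition is contracting

**Lemma 9.** *The vector $\mathbf U(\rho)$ is finite, $Y\le Y_c(X)$, and $J$ has spectral radius less than $1$.*

*Proof.* The second assertion follows from the first and (5).

*Model (M).* We have $S,P\preceq N$ and $xzN\preceq R$. So (M1) gives $\rho=x_0$ and $\mathbf U'(\rho)<\infty$. The row of $J$ belonging to $A$ vanishes. Let $J_0$ be the block belonging to $\mathbf U_0=(R,N,S,P)$. Differentiating (4) shows that $J_0\mathbf U_0'(\rho)<\mathbf U_0'(\rho)$ in every coordinate, which proves the claim.

*Models (L) and (U).* Differentiating (P1) gives, at any point of convergence,
$$XQ_X=Y\Big(\frac{r(1+r)^2(1+s)^2}{(1+r+s)^4}-\frac{XY}{(1+XY)^2}\Big).$$
On the critical curve this equals
$$\frac{16(3r-1)(18r+1)}{81\,r(1+r)^3(9r+1)^2}.$$
A point of convergence with $1\le Y\le\frac43$ is dominated by a critical point with $\frac12\le r\le\frac59$. Bound the numerator at $r=\frac59$ and the denominator at $r=\frac12$. Using also $v-2\ge2$ and $m-1\le3(v-2)$, we get at every such point
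$$X\le0.052,\quad XY^2\le0.093,\quad XQ_X\le0.03,\quad Q\le0.015,\quad YQ_Y\le0.09.\tag{6}$$

By (5), $Q$ converges at $(A(x),N(x))$ for $x<\rho$. We have $N(0)=1$. If $N(x)=\frac43$ for some $x<\rho$, then (3) and (6) would give $\frac43\le1+\frac73\cdot0.108$, which is false. Hence $\rho$ is finite, $1\le Y\le\frac43$, and (6) holds at $(X,Y)=(A(\rho),N(\rho))$.

Finally, apply $J$ to the positive vector $(X,Y)$. The first coordinate of the result is $3X^2Y\le0.21X$. The second is
$$Y(XY^2+Q)+(1+Y)(3XY^2+XQ_X+YQ_Y)\le(0.108+2\cdot0.399)\,Y<0.91\,Y.\qquad∎$$

### 5.3 Consequences

A *Boltzmann* object is chosen proportionally to its weight at $x=\rho$. Let $\alpha$ and $\eta$ be the sizes of Boltzmann objects of $\mathcal A$ and $\mathcal N$.

**Proposition 10.** *In each model the following hold.*

*(a) $Y=Y_c(X)$.*

*(b) There is $\delta_0>0$ such that the objects of size at least $n$ with no core of more than $\delta_0n$ edges have total weight $O(n^{-5})$ at $x=\rho$.*

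*(c) $\mathbb P(\alpha\ge n)\le Cn^{-3/2}$ and $cn^{-3/2}\le\mathbb P(\eta\ge n)\le Cn^{-3/2}$.*

*(d) The pole distance $\ell$ of a Boltzmann $\mathcal N$-object has an exponential tail, and $\mathbb P(\ell=1)>0$.*

*(e) A Boltzmann object of $\mathcal A$ or $\mathcal N$ has diameter greater than $k$ with probability $o(k^{-4})$.*

*Proof.* (a), (b). Let $\mathbf U_{K,L}$ count the objects of size at most $L$ whose cores have at most $K$ edges. Its coordinates are polynomials. We have $\mathbf U_{K,L}\preceq\mathbf F_K(x,\mathbf U_{K,L})$, where $\mathbf F_K$ keeps only the terms of $Q$ with $m\le K$. A coefficientwise inequality can be differentiated, so
$$x\mathbf U_{K,L}'\le x\,\partial_x\mathbf F_K+(\partial_{\mathbf U}\mathbf F_K)\,x\mathbf U'_{K,L}.\tag{7}$$

Fix a matrix $J^*$ of spectral radius less than $1$ and a vector $\mathbf f$, which exceed $J$ and $\rho\,\partial_x\mathbf F(\rho,\mathbf U(\rho))$ strictly in every entry. Choose $C_1$ with $(I-J^*)^{-1}\mathbf f\le\frac12C_1\mathbf U(\rho)$, and put $\lambda=(\log K)/(8C_1K)$.

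Consider the box $x\le\rho e^\lambda$, $\mathbf U\le e^{C_1\lambda}\mathbf U(\rho)$. By (P2), on this box the truncated $Q$ and its first derivatives exceed the values of $Q$ and its derivatives at $(X,Y)$ by at most
$$C\sum_{m\le K}m^{-3/2}\big(e^{2C_1\lambda m}-1\big)=O(K^{-1/4}\log K).$$
So for large $K$ we have $\partial_{\mathbf U}\mathbf F_K\le J^*$ and $x\,\partial_x\mathbf F_K\le\mathbf f$ on the box.

By (7), $x\mathbf U'_{K,L}\le\frac12C_1\mathbf U(\rho)$ as long as $(x,\mathbf U_{K,L}(x))$ is in the box. This point is in the box at $x=\rho$, and at that speed it cannot leave before $x=\rho e^\lambda$. Letting $L\to\infty$ gives
$$\mathbf U_{K,\infty}(\rho e^\lambda)\le e^{C_1\lambda}\mathbf U(\rho).$$
With $K=\lfloor\delta_0n\rfloor$, the weight in (b) is therefore at most $Ce^{-\lambda n}$. This is $O(n^{-5})$ if $\delta_0$ is small.

If $Y<Y_c(X)$, then $Q$ is analytic at $(X,Y)$. The same argument then works with $K=\infty$ and a small fixed $\lambda>0$. It gives $\mathbf U(\rho e^\lambda)<\infty$, contradicting the definition of $\rho$.

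(c) Consider any property of nodes of parse trees. Let $\mathbf b_0$ be the vector of weights of the objects whose top node has the property. Let $\mathbf b$ be the vector of weights of those in which some node has it. Then $\mathbf b\le\mathbf b_0+J\mathbf b$, so
$$\mathbf b\le(I-J)^{-1}\mathbf b_0.\tag{8}$$
By (8) and (P2), the objects having a core with more than $\delta_0n$ edges have weight $O(n^{-3/2})$. With (b), this gives the upper bounds. For the lower bound use (5), (a) and (P2), noting that a core with more than $3n$ edges has more than $n+2$ vertices.

(d) The single edge has $\ell=1$. Now take a network with $\ell=k$, embedded with both poles on the outer face. A boundary path between the poles contains a vertex at each distance $1,\dots,k-1$ from the first pole. Fix one such vertex for each distance.

Add a new vertex in the outer face. Join it to the first pole and to an arbitrary subset of those $k-1$ vertices, and make it the new first pole. The result is a network. The original network and the subset can be recovered from it, given which of the at most $k$ neighbours of the new pole is the old pole.

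Each new edge has weight $y=1$ in (L) and (U). In (M) it has weight $y=zR(\rho)^2$, including its two inserted maps. Comparing total weights gives $\rho y(1+y)^{k-1}\,\mathbb P(\ell=k)\le k$.

(e) The objects whose parse tree has depth at least $j$ have weight at most $J^j\mathbf U(\rho)$. By (P2) and (P4), the sum of $X^vY^m$ over rooted cores of diameter greater than $k$ is $O(k^{-5})$. Combine these bounds with (8) and (d). With probability $1-O(k^{-5})$, the parse tree has depth at most $C\log k$, all its $\mathcal N$-objects have $\ell\le C\log k$, and all its cores have diameter at most $k$.

On this event, the root or poles of each child lie within distance $Ck\log k$ of the root or a pole of its parent. So the diameter is at most $Ck\log^2k$, which proves (e). ∎

## 6. The giant core and the proof of Theorem 2

From now on, $T$ is a rooted 3-connected map with $v$ vertices and $m$ edges. Decorate it with independent Boltzmann objects, and let $\Sigma_T$ be their total size. This is the number of vertices of the resulting graph or map. Put $\mu=\beta\,\mathbb E\alpha+\mathbb E\eta$, so that $\mathbb E\Sigma_T=\mu m+O(m^{0.6})$ for typical $T$.

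**Lemma 11.** *(a) Every sequence $m_i\to\infty$ has a subsequence along which*
$$m_i^{2/3}\,\mathbb P(\Sigma_T=n)=\psi\big((n-\mu m)/m_i^{2/3}\big)+o(1),$$
*uniformly in $n$ and in typical $T$ with $m=m_i+O(m_i^{2/3})$. Here $\psi$ is a bounded, uniformly continuous probability density whose Fourier transform has no zero.*

*(b) If $T$ is typical and $|n-\mu m|\ge m^{2/3}$, then $\mathbb P(\Sigma_T=n)\le Cm^{1/3}|n-\mu m|^{-3/2}$.*

*Proof.* By Proposition 10(c), the characteristic functions of $\alpha-\mathbb E\alpha$ and $\eta-\mathbb E\eta$ are $1+O(|\theta|^{3/2})$. We also have
$$1-|\mathbb Ee^{i\theta\eta}|^2\ge\mathbb P(\eta=0)\,\mathbb E[1-\cos\theta\eta]\ge c|\theta|^{3/2}\qquad(|\theta|\le\pi).\tag{9}$$
Here we used that $\eta$ charges $0$ and $1$, and that $\mathbb P(t/L\le\eta\le t)\ge ct^{-3/2}$ for a large constant $L$ and all large $t$.

The variables $(\Sigma_T-\mu m)/m_i^{2/3}$ are thus tight. Changing $o(m)$ of the centred summands changes them by $o_p(1)$. So along a subsequence they converge to a single law, uniformly in the allowed $T$. This law is infinitely divisible, so its Fourier transform has no zero. Fourier inversion, with domination supplied by (9), proves (a).

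By (9), a sum containing at least $cm$ copies of $\eta$ has all its atoms bounded by $Cm^{-2/3}$. By truncation at $y$ and Chebyshev's inequality, a sum of $O(m)$ decoration sizes deviates from its mean by more than $y$ with probability at most $Cmy^{-3/2}$.

Split $\Sigma_T$ into two sums, each containing about half of the edges. If $\Sigma_T=n$, then one of them deviates by at least $|n-\mathbb E\Sigma_T|/2$ and the other takes a prescribed value. This proves (b). ∎

Call a core *big* if $m>\delta_0n$. Define a measure $\Lambda_n$ on decorated big rooted cores as follows. The map $T$ gets weight $X^vY^m/(4m)$, its decorations are independent Boltzmann objects, and we restrict to the event $\Sigma_T=n$.

Necessarily $m\le3n$, and atypical $T$ have negligible mass. By (P2) and Lemma 11(b), the terms with $|n-\mu m|>Ln^{2/3}$ have mass $O(L^{-1/2}n^{-7/2})$. By Lemma 11(a), the remaining terms form a Riemann sum. Since $\int\psi=1$ along every subsequence, the total mass satisfies
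$$|\Lambda_n|\sim\tfrac14c_X\,\mu^{5/2}\,n^{-7/2}.\tag{10}$$

Let $\mathbb P_n=\Lambda_n/|\Lambda_n|$. The same computation gives the law of $T$ under $\mathbb P_n$. We have $m=n/\mu+O_p(n^{2/3})$. Along a subsequence as in Lemma 11(a), suppose that $n=\mu m_i+(s+o(1))m_i^{2/3}$. Then for every bounded function $\Phi$,
$$\mathbb E_n\Phi(T)=\int_{\mathbb R}\mathbb E\,\Phi\big(\mathsf T_{\lfloor m_i+tm_i^{2/3}\rfloor}\big)\,\mu\,\psi(s-\mu t)\,dt+o(1).\tag{11}$$
The integrand is read as $0$ when the index is less than $8$. In particular, $\operatorname{diam}T\le m^{0.3}$ w.h.p.

The computation also shows that $n^{2/3}\,\mathbb P(\Sigma_T=n)$, as a function of $T$, is bounded away from $0$ in $\mathbb P_n$-probability. This lets us remove the conditioning. An event has $\mathbb P_n$-probability $o(1)$ if, for independent decorations and uniformly in $T$, either of the following holds.

* **(C1)** It has probability $O(1/n)$.
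* **(C2)** It has probability $o(1)$, and it ignores the decorations of some set of at least $m/3$ edges.

For (C2), note that the total size of the ignored decorations has atoms $O(n^{-2/3})$.

Apply (C2) to each half of the edges in turn, using Proposition 10(c) and (e). Under $\mathbb P_n$,
$$\text{the decorations have maximal size }o_p(n)\text{ and maximal diameter }o_p(n^{1/4}).\tag{12}$$
In particular, $T$ is w.h.p. the only big core.

**Proposition 12.** *The graph or map obtained under $\mathbb P_n$ is at total variation distance $o(1)$ from $G_n$ in (L) and (U), and from $M_n$ in (M) after rooting at a uniform corner. In (L) and (U), the series $\mathcal C(x)$ of connected planar graphs satisfies $\rho^n[x^n]\mathcal C(x)\sim|\Lambda_n|$.*

*Proof.* By Proposition 10(b), the graphs or maps with $n$ vertices and no big core have weight $O(n^{-5})$, which is negligible.

In (L), a graph with a distinguished core comes from exactly $4m$ decorated rooted maps, since there are two embeddings and $2m$ root edges. So $\Lambda_n$ gives each graph the mass $\rho^n/n!$ times its number of big cores. Now use (10) and (12).

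In (U), an isomorphism class of graphs with a distinguished *asymmetric* core also comes from exactly $4m$ decorated rooted maps, and so has mass $\rho^n$. The classes with a given symmetric core have total weight at most $X^vY^m\,\mathbb P(\Sigma_T=n)$, and the same bound holds for their $\Lambda_n$-mass. This bound depends only on $(v,m)$. By (P3), its sum over symmetric big cores is $o(|\Lambda_n|)$. Conclude as before.

In (M), a rooted map $M$ receives the mass $w(M)/(4e(M))$ times its number of big cores. By (M3), $e(M)=(\kappa+o(1))n$ outside a set that is negligible for both measures. Conclude as before. ∎

For labelled graphs, the existence of a giant core was already known [GNR].

**Proof of Theorem 2.** Proposition 12 and (10) give the formula for connected graphs, with $\gamma=1/\rho$.

The series of all unlabelled planar graphs is $\mathcal G(x)=\exp\sum_{k\ge1}\mathcal C(x^k)/k$. Since $\rho<1$, the terms with $k\ge2$ have a sum that is analytic beyond $\rho$. The coefficients of $\mathcal C(\rho x)$ are regularly varying and summable, so [CNW] gives
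$$[x^n]\mathcal G\sim\mathcal G(\rho)\,[x^n]\mathcal C.$$

It follows that the largest component has $n-j$ vertices with probability tending to $\rho^j[x^j]\mathcal G/\mathcal G(\rho)$. These limits sum to $1$, so the largest component has $n-O_p(1)$ vertices. The same holds in (L), where $\mathcal G=e^{\mathcal C}$.

It remains to bound $\gamma$. It is at least the labelled growth constant $27.226\ldots$ of [GN]. For the upper bound we sharpen (3) at $x=\rho$. Splitting at the first cut vertex shows that series networks have weight exactly $S=XY^2/(1+XY)$. Networks containing the edge between the poles have weight $(1+Y)/2$. Therefore
$$Y\le1+(1+Y)(S+Q),\qquad X\le\rho+\tfrac12X^2(1+Y).\tag{13}$$

The point $(X,Y)$ is critical, with parameter $r\in[\frac12,\frac59]$. Writing $u=r(3r+2)$, (P1) gives
$$Y=\frac1{u-1},\qquad S=\frac{3r-1}{(1+r)^2(9r+1)},\qquad Q=\frac{5S}{27u}.$$
The first inequality in (13) becomes $2-u\le S\,(u+\frac5{27})$. Both $u$ and $S$ increase on this interval. At $r=0.531$ the left side exceeds $0.0921$ and the right side is below $0.0917$.

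Hence $r>0.531$, which gives $X>0.037577$ and $Y<1.102$. The second inequality in (13) now gives $\rho>0.03609$, so $\gamma<27.71$. ∎

## 7. Proof of Theorem 1

We work under $\mathbb P_n$ and write $\mathsf G$ for the decorated graph or map. For a law $\nu$ as in Section 4, put
$$\mathbb T^\nu=\big(V(T),\,m^{-1/4}\bar d_\nu\big).$$
This space is a function of $T$ alone.

Let $\mathcal F$ be the set of functions $f:V(T)\to[0,1]$ that are $1$-Lipschitz for $m^{-1/4}d_T$. For an edge $e$, let $f(e)$ be the value at its first endpoint. Put
$$\Delta(T)=\sup_{f\in\mathcal F}\Big|\frac1v\sum_{u\in V(T)}f(u)-\frac1m\sum_{e\in E(T)}f(e)\Big|.$$
Finally, let $\mathrm{pr}:V(\mathsf G)\to V(T)$ fix the core and send every other vertex to the root or first pole of its decoration.

### 7.1 Reduction to the core

Let $\chi$ be an integrable function of a Boltzmann $\mathcal N$-object, and let $\chi_e$ be its value on the decoration of $e$. We claim that
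$$\sup_{f\in\mathcal F}\Big|\sum_e(\chi_e-\mathbb E\chi)f(e)\Big|=o_p(n),\tag{14}$$
and likewise for the vertex decorations.

Take a closed walk of length $2m$ covering $T$, and cut it into segments of length about $m^{1/8}$. Assign each edge to the first segment that visits it. Any $f\in\mathcal F$ varies by $O(m^{-1/8})$ on a segment. So the supremum is at most
$$\sum_{\text{segments }I}\Big|\sum_{e\in I}(\chi_e-\mathbb E\chi)\Big|+O(m^{-1/8})\sum_e|\chi_e-\mathbb E\chi|.$$
For independent decorations this has mean $o(m)$, by the law of large numbers in $L^1$. Treating each half of the edges separately and using (C2) proves (14). The proof for vertices is the same.

**Lemma 13.** *In any of the three models, let $\nu$ be the law of $\ell$. If $\Delta(T)=o_p(1)$, then the GHP distance between $(V(\mathsf G),m^{-1/4}d_{\mathsf G})$ and $\mathbb T^\nu$ is $o_p(1)$.*

*Proof.* By (12), $\mathrm{pr}$ moves points by $o_p(n^{1/4})$. On $V(T)$, the metric $d_{\mathsf G}$ is the first-passage metric whose edge lengths are the pole distances. By Lemma 7, Proposition 10(d) and (C1), it equals $\bar d_\nu+o_p(n^{1/4})$ uniformly.

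By (14), uniformly in $f\in\mathcal F$,
$$\sum_{V(\mathsf G)}f\circ\mathrm{pr}=\mathbb E\alpha\sum_{V(T)}f+\mathbb E\eta\sum_{E(T)}f+o_p(n).\tag{15}$$
Since $\Delta(T)=o_p(1)$, the image under $\mathrm{pr}$ of the uniform measure is close to the uniform measure on $V(T)$ in the bounded-Lipschitz distance for $m^{-1/4}d_T$. It is therefore close in the Prokhorov distance. The same then holds for $m^{-1/4}\bar d_\nu$, because $\bar d_\nu\le Cd_T$. ∎

### 7.2 The core of the map

**Lemma 14.** *In model (M), $\Delta(T)=o_p(1)$.*

*Proof.* Fix $\epsilon>0$. We first show that w.h.p. every set $H\subseteq V(M_n)$ with at most $n^{0.9}$ boundary edges satisfies
$$\big|e(H)-\kappa|H|\big|\le2\epsilon n,\tag{16}$$
where $e(H)$ counts the edges inside $H$.

We may assume that $e(M_n)\le2\kappa n$. Deleting the boundary edges of $H$ leaves at most $n^{0.9}+1$ connected maps $M^{(i)}$, which we root arbitrarily. The original map can be reassembled from their list in at most $\exp(O(n^{0.9}\log n))$ ways. If (16) fails, then
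$$\sum_i\big(|e(M^{(i)})-\kappa v(M^{(i)})|-\epsilon v(M^{(i)})\big)\ge\epsilon n.$$
By (M3), the maps for which this happens have total weight at most $\exp(O(n^{0.9}\log n)-\theta\epsilon n)$. With (M1), this proves the claim.

Now let $f\in\mathcal F$ and $\tilde f=f\circ\mathrm{pr}$. Along an edge of $\mathsf G$, $\tilde f$ changes by at most $m^{-1/4}$. So the number of boundary edges of $\{\tilde f>t\}$, integrated over $t\in[0,1]$, is $O(n^{3/4})$. Hence (16) applies to these level sets for all $t$ outside a set of measure $o(1)$. Integrating over $t$ gives, uniformly in $f$,
$$\sum_{E(\mathsf G)}\tilde f=\kappa\sum_{V(\mathsf G)}\tilde f+o_p(n).$$

The number of edges of a Boltzmann $\mathcal N$-object is integrable, by (M3) and (4). So by (14), the left side is a constant times $\sum_{E(T)}f$, up to $o_p(n)$. Evaluate the right side by (15), where $\alpha=1$. We obtain
$$\sum_{V(T)}f=c'\sum_{E(T)}f+o_p(n)$$
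for a constant $c'$. Taking $f=1$ shows that $v/m\to c'$, and the lemma follows. ∎

**Proposition 15.** *Let $\nu$ be a law on the positive integers with an exponential tail and $\nu(\{1\})>0$. In model (M), $\mathbb T^\nu$ converges to $\mathbf S$ with its distances multiplied by a positive constant.*

*Proof.* Let $\nu_0$ be the law of $\ell$ in (M). For $\nu=\nu_0$, the assertion follows from (M2), Proposition 12, and Lemmas 13 and 14. For general $\nu$, we construct a local rule on the map that imitates lengths of law $\nu$ on its core.

*The rule.* Fix a positive integer $K$. For distinct vertices $s,t$ of a map, an *$st$-bridge* is either an edge $st$, or a component of the map minus $\{s,t\}$ that is adjacent to both $s$ and $t$, together with its attaching edges. The *piece* $\Pi(s,t)$ is the union of the $st$-bridges that have at most $K$ edges. We call $s$ and $t$ its poles.

For a nonempty piece, the sum of its marks modulo $1$ is uniform. Applying the quantile function of $\nu$ to this sum gives a variable $W(s,t)$ of law $\nu$.

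Given an edge $f$, suppose that a unique pair $\{s,t\}$ maximizes the number of edges of $\Pi(s,t)$ subject to $f\in\Pi(s,t)$. Then put
$$\omega(f)=K^{-2}+\tfrac12\min(W(s,t),K)\cdot\#\{\text{endpoints of }f\text{ in }\{s,t\}\}.$$
Otherwise put $\omega(f)=K^{-2}+1$. This is a local rule, with $a=K^{-2}$, $b=K+1$ and $r_0=2K+2$.

*Its effect on the core.* Suppose $v>K+3$. A 3-connected graph stays connected when any two vertices or edges are deleted. So after deleting any two vertices $s,t$ of $\mathsf G$, the remaining core vertices lie in one component, which has more than $K$ edges. Hence a core vertex can belong to a piece only as a pole.

Since $T$ is simple, it follows that each piece lies within a single decoration $\mathsf N_e$ and can be recognized from $\mathsf N_e$ alone. Therefore the $\omega$-distance $W'_e$ between the poles within $\mathsf N_e$ is a fixed function of $\mathsf N_e$ and its marks. Let $\nu_K$ be its law for a Boltzmann decoration. It has three properties.

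1. $W'_e\ge1$. Indeed, a path between the poles pays at least $\frac12$ at each of its two ends.
2. $W_e'\le(K+1)\,\ell(\mathsf N_e)$, so $\nu_K$ has an exponential tail. Moreover $\mathbb E[W_e'\mid\mathsf N_e]\le C\ell(\mathsf N_e)$, with $C$ independent of $K$.
3. If $\mathsf N_e$ has at most $K$ edges and poles $s,t$, then $0\le W'_e-\min(W(s,t),K)\le1/K$.

To check property 3, note that every simple path from $s$ to $t$ in $\mathsf N_e$ lies in $\Pi(s,t)$. Suppose another piece $\Pi(s',t')$ shares an edge with an $st$-bridge of $\Pi(s,t)$. Its own bridge through that edge has no core vertex in its interior, so it lies inside that $st$-bridge. One of $s',t'$ is then an inner vertex of the $st$-bridge, and by the same reasoning all of $\Pi(s',t')$ lies inside it. Moreover $\Pi(s',t')$ misses $s$ or $t$, so it is strictly smaller than $\Pi(s,t)$. Thus the rule selects $\{s,t\}$ for every edge of $\Pi(s,t)$, which gives property 3.

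By properties 2 and 3, we can couple $W'\sim\nu_K$ with $W\sim\nu$ so that
$$\mathbb E|W'-W|\le K^{-1}+\mathbb E(W-K)_++C\,\mathbb E[\ell;\ e(\mathsf N_e)>K].$$
The right side tends to $0$ as $K\to\infty$. By Lemma 8, $\bar d_{\nu_K}/\bar d_\nu\to1$, uniformly over all graphs and all pairs of distinct vertices.

*Conclusion.* Fix $K$. By Lemma 7 and (C1), on $V(T)$ the metrics $d_\omega$ and $d_{\mathsf G}$ agree with $\bar d_{\nu_K}$ and $\bar d_{\nu_0}$ up to $o_p(n^{1/4})$. Theorem 3 and Proposition 12 then give a constant $c_K>0$ with
$$\max|\bar d_{\nu_K}-c_K\bar d_{\nu_0}|=o_p(n^{1/4}).$$
The $\bar d_{\nu_0}$-diameter of $T$ has exact order $n^{1/4}$ in probability. So $c_K/c_{K'}\to1$ as $K,K'\to\infty$, and $c_K$ has a limit $c_\nu\in(0,\infty)$. Therefore $\max|\bar d_\nu-c_\nu\bar d_{\nu_0}|=o_p(n^{1/4})$, and the case $\nu=\nu_0$ finishes the proof. ∎

### 7.3 From maps to graphs

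Fix model (L) or (U). Denote its parameters by $X$ and $\mu'$, and let $\nu$ be its law of $\ell$. Take model (M) with $x_0=X$, and let $\mu$ be its parameter. The two models then involve the same random maps $\mathsf T_m$, and differ only in the law of $m$. We compare them by the argument of [S5].

Let $\Phi$ be a bounded function of rooted 3-connected maps with $\mathbb E_n\Phi(T)\to0$ in (M). We claim that the same holds in the graph model.

Given any sequence $n_i\to\infty$, put $m_i=\lfloor n_i/\mu'\rfloor$. Pass to a subsequence along which Lemma 11(a) holds in both models, with density $\psi$ for maps and $\psi'$ for graphs. The functions
$$\varphi_i(t)=\mathbb E\,\Phi\big(\mathsf T_{\lfloor m_i+tm_i^{2/3}\rfloor}\big)$$
are uniformly bounded. Applying (11) to maps with $\lfloor\mu m_i+sm_i^{2/3}\rfloor$ vertices gives
$$\int\varphi_i(t)\,\psi(s-\mu t)\,dt\to0\qquad\text{for every }s\in\mathbb R.$$

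The Fourier transform of $\psi$ has no zero. By Wiener's Tauberian theorem, the functions $t\mapsto\psi(s-\mu t)$ span a dense subspace of $L^1(\mathbb R)$. Hence $\int\varphi_i(t)\psi'(-\mu't)\,dt\to0$. By (11) for graphs, $\mathbb E_{n_i}\Phi(T)\to0$. This proves the claim.

Apply the claim first to $\Phi=\Delta$. By Lemma 14, $\Delta(T)=o_p(1)$ in the graph model.

Next apply it to $\Phi(T)=F(\mathbb T^\nu)-\mathbb EF(\mathbf S')$, where $F$ is bounded and GHP-continuous and $\mathbf S'$ is the limit in Proposition 15. That proposition applies to $\nu$ by Proposition 10(d). We obtain $\mathbb T^\nu\to\mathbf S'$ in the graph model.

Lemma 13, Proposition 12 and the convergence $m/n\to1/\mu'$ now prove Theorem 1 for $G_n$.

Finally, the largest component of a uniform planar graph has $n-O_p(1)$ vertices, as shown in Section 6. Given its size, provided that this exceeds $n/2$, it is uniform among connected planar graphs of that size. So it has the same limit. ∎
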